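\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\thmref}[1]{Theorem~\ref{#1}}
\newcommand{\lemref}[1]{Lemma~\ref{#1}}
\newcommand{\rmkref}[1]{Remark~\ref{#1}}
\newcommand{\mf}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[The $L^1$ ergodic theorem for Hecke averages]{Failure of the $L^1$ ergodic theorem for Hecke averages and adelic balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the pointwise ergodic theorem for height balls in a split semisimple group over the finite adeles fails in $L^1$ for every free action, and that under a spectral gap it holds in a class larger than $L\log L$. For example, on the modular surface the averages
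\[ \Big(\sum_{n\le X}\sigma(n)\Big)^{-1}\sum_{n\le X}T(n)f \]
are unbounded almost everywhere for some $f\in L(\log L)^{1/14}$, while for an absolute constant $\gamma<1$ they converge almost everywhere for all $f\in L(\log L)^{\gamma}$.
\end{abstract}
\maketitle

\section{Introduction}
Hecke points equidistribute on arithmetic quotients, and one may ask how rough the test function is allowed to be. Consider first the modular surface $Y=SL(2,\mf Z)\backslash\mf H$ with its invariant probability measure $\mu$, and put
\[ T(n)f(z)=\sum_{ad=n}\ \sum_{b \bmod d}f\Big(\frac{az+b}{d}\Big),\qquad A_Xf=\frac{\sum_{n\le X}T(n)f}{\sum_{n\le X}\sigma(n)}. \]
If $f$ is continuous with compact support, then
\begin{align}\label{conv}
A_Xf(z)\longrightarrow\int f\,d\mu\qquad (X\to\infty)
\end{align}
for every $z$; see \cite{cou}. The reason is that on functions of mean zero the $L^2$ norm of $A_X$ decays like a power of $X$. The spectral method of Margulis, Nevo and Stein \cite{mns} and of Gorodnik and Nevo \cite{gn} turns such a decay into \eqref{conv} for almost every $z$ whenever $f\in L^q$ with $q>1$. Pushed to its limit, the method reaches the class $L\log L$; see \rmkref{llogl}. Here and below, $L(\log L)^\gamma$ consists of the functions with
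\[ \int |f|\log^\gamma(e+|f|)\,d\mu<\infty . \]

Whether integrability alone suffices for ball averages on semisimple groups, as it does in Birkhoff's theorem, is a well-known question; see Nevo's survey \cite{ne}. The corresponding weak $(1,1)$ maximal inequality holds on symmetric spaces by a theorem of Str\"omberg \cite{st}, and also on regular trees (see \cite{nt}). For the spherical averages on a free group, $L\log L$ suffices by a theorem of Bufetov \cite{bu}, and Tao \cite{ta} constructed a special action in which $L^1$ does not.

In this note we answer the question for split semisimple groups over the finite adeles, where the ball averages are averages of Hecke operators. The answer is negative even for the standard arithmetic actions, and the threshold lies strictly between $L^1$ and $L\log L$.

\begin{thm}\label{modthm}
{\rm(i)} There is a non-negative $f\in L(\log L)^{1/14}$ on $Y$ such that
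\[ \limsup_{X\to\infty}A_Xf(z)=\infty\quad\text{for almost every } z. \]
{\rm(ii)} There is an absolute constant $\gamma<1$ such that \eqref{conv} holds almost everywhere for every $f\in L(\log L)^\gamma$.
\end{thm}

This is the case $PGL_2$ of the following result. Let $G$ be the group of points of a split semisimple $\mf Q$-group over the finite adeles, with finitely many primes omitted if we wish. Let $K$ be its standard maximal compact subgroup, and let $\beta_X$ be the average over the elements of height at most $X$. The precise definitions are in section~\ref{setup}. Mean ergodic theorems for adelic balls are proved in \cite{gmo,gn2}.

\begin{thm}\label{mainthm}
Let $G$ act on a standard probability space $(\Omega,\mu)$, preserving $\mu$.

{\rm(i)} Suppose that the action is free in the sense of \eqref{free}. Then there is a non-negative $K$-invariant $f\in L(\log L)^c$ with $\limsup_X\beta_Xf=\infty$ almost everywhere. Here $c>0$ depends only on the group and the height.

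{\rm(ii)} Suppose that the action has a spectral gap in the sense of \eqref{gap}. Then there is $\gamma<1$ such that $\beta_Xf\to\int f\,d\mu$ almost everywhere for every $K$-invariant $f\in L(\log L)^\gamma$.
\end{thm}

Both parts apply to the space of lattices of any rank $n\ge2$, and to the rational rotations of the sphere ordered by denominator. The proof of (i) also shows that the analogue of Str\"omberg's theorem is false on $G/K$; see \rmkref{group}. We do not determine the critical exponent.

Our approach to (i) is to make the Hecke operators at many primes of nearly equal size reinforce one another at the same point, much as they do in the amplifier of Iwaniec and Sarnak \cite{is}. The configurations we use are related to those of Rudin \cite{ru} for Riemann sums. For primes near $P$ we can prescribe the number of reinforcing terms almost anywhere between $1$ and $P$. We use this freedom to make unusually many factorization types of integers produce the same value of the maximal function. For (ii) we show that no function can take this resonance too far. Each prime factor $p$ lowers the typical value of an average by a factor lying between two fixed powers of $p$, and this gives a bound of Littlewood--Offord type.

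\section{Notation and setup}\label{setup}
\subsection{Groups and heights}
Let $\mf G\ne1$ be a connected split semisimple group over $\mf Q$ with its Chevalley model, and let $\iota\colon\mf G\to GL_d$ be a faithful representation. Put $G_p=\mf G(\mf Q_p)$ and $K_p=\mf G(\mf Z_p)$. Fix a finite set $S$ of primes such that for $p\notin S$ the lattice $\mf Z_p^d$ is $K_p$-stable and has a basis of weight vectors. All primes below lie outside $S$. Let
\[ G={\prod_p}'\,G_p,\qquad K=\prod_pK_p,\qquad H(g)=\prod_p\max_{i,j}|\iota(g_p)_{ij}|_p , \]
and let $V(X)$ be the number of $g\in G/K$ with $H(g)\le X$. Implied constants may depend on these data and on the constants in \eqref{gap}.

By the Cartan decomposition, $G_p$ is the disjoint union of the sets $K_p\xi(p)K_p$ over the dominant cocharacters $\xi$. We say that the elements of this set have \emph{type} $\xi$. Their height is $p^{h(\xi)}$, where $h(\xi)$ is the maximum of $-\langle\chi,\xi\rangle$ over the weights $\chi$ of $\iota$. The weights span and have sum zero, so the piecewise linear function $h$ is positive away from $0$. Let $\rho(\xi)=\sum_{\alpha>0}\langle\alpha,\xi\rangle$. By Macdonald's formula \cite{ma}, the number $D_p(\xi)$ of cosets of type $\xi$ satisfies
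\begin{align}\label{deg}
p^{\rho(\xi)}\le D_p(\xi)\le p^{\rho(\xi)}\big(1+O(1/p)\big).
\end{align}

Define
\[ a=\sup_{\xi\ne0}\frac{\rho(\xi)+1}{h(\xi)}. \]
The maximum $a_0$ of $\rho/h$ on the dominant cone is attained at a lattice point, so $a>a_0$. As $(\rho+1)/h\le a_0+1/h$, the supremum $a$ is attained, and by finitely many cocharacters $\xi_1,\dots,\xi_b$ only. We write $h_\tau,\rho_\tau$ for the values at $\xi_\tau$, so that $ah_\tau=\rho_\tau+1$ and $\rho_\tau\ge1$. For the same reason there is $0<\epsilon<1$ such that $ah(\xi)-\rho(\xi)\ge1+2\epsilon h(\xi)$ for all other $\xi\ne0$. Hence
\begin{align}\label{local}
z_p:=\sum_\xi \frac{D_p(\xi)}{p^{ah(\xi)}}=1+\frac bp+O(p^{-1-\epsilon}),\qquad \sum_{\xi\ne0}\frac{D_p(\xi)}{p^{ah(\xi)}}\,e^{\epsilon h(\xi)}\ll\frac1p .
\end{align}
Likewise $\sum_{g\in G/K}H(g)^{-s}$ is the product of $\prod_\tau\zeta(h_\tau s-\rho_\tau)$ and an Euler product which converges absolutely in a half-plane $\mathrm{Re}\,s>a-\epsilon'$ and is non-zero at $s=a$. Its only singularity in $\mathrm{Re}\,s\ge a$ is therefore a pole of order $b$ at $s=a$. Delange's Tauberian theorem \cite{de} now gives the familiar formula (cf.\ \cite{gmo})
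\begin{align}\label{vol}
V(X)\sim C\,X^a(\log X)^{b-1},\qquad C>0 .
\end{align}

\subsection{Hecke averages}\label{examples}
Let $G$ act on the right on a standard probability space $(\Omega,\mu)$ by a measure preserving Borel action. All functions on $\Omega$ are assumed $K$-invariant. We put
\[ T_gf(\omega)=\int_Kf(\omega kg)\,dk,\qquad \beta_Xf(\omega)=\frac1{V(X)}\sum_{g\in G/K,\ H(g)\le X}f(\omega g). \]
We call the action \emph{free} if
\begin{align}\label{free}
\text{for almost every $\omega$, the orbits $\omega gK$ with $g\in G/K$ are distinct.}
\end{align}
This holds if almost all stabilizers are trivial. We say that the action has a \emph{spectral gap} if for some $0<\theta\le1$
\begin{align}\label{gap}
\Big\|T_gf-\int f\,d\mu\Big\|_2\ll H(g)^{-\theta}\|f\|_2\qquad(g\in G,\ f\in L^2).
\end{align}

For the main example take $\mf G=PGL_n$, $\iota=\mathrm{Sym}^n\otimes\det^{-1}$ and $S=\emptyset$. Then $G/K$ is the set of sublattices of $\mf Z^n$ of finite index which lie in no $m\mf Z^n$ with $m>1$, and $H$ is the index. Let $\Omega=\mf G(\mf Q)\backslash\mf G(\mf A)/K_\infty$ with $K_\infty\subset\mf G(\mf R)$ compact. Condition \eqref{free} holds because a non-trivial element of $\mf G(\mf Q)$ fixes only a null set in $\mf G(\mf R)/K_\infty$. Condition \eqref{gap} is the known bound towards the Ramanujan conjecture; see \cite{cou}. For $n=2$ and $K_\infty=PSO(2)$ we have $\Omega/K=Y$, $a=2$, $b=h_1=\rho_1=1$, and
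\begin{align}\label{AX}
\sum_{n\le X}T(n)=\sum_{m\le\sqrt X}V(X/m^2)\,\beta_{X/m^2}.
\end{align}

Inner forms are covered by enlarging $S$. For instance, $SO_3$ is isomorphic to $PGL_2$ at all odd primes and has class number one. With $S=\{2\}$ we get $\Omega/K=SO_3(\mf Z)\backslash S^2$, and $\beta_X$ is the average over the rational rotations with denominator at most $X$. Here \eqref{gap} follows from Deligne's bound, as in \cite{lps}.

\subsection{The trivial bound}
For integers $t\ge0$ let
\[ \alpha_tf(\omega)=\frac1{V(e^t)}\sum_{g\in G/K,\ e^{t-1}<H(g)\le e^t}f(\omega g). \]
By \eqref{vol} we have $\sup_X\beta_Xf\ll\sup_t\alpha_tf$ for $f\ge0$. Consider the inequality
\begin{align}\label{weak}
\mu\Big\{\max_{t\le N}\alpha_tf>\lambda\Big\}\ll\frac{N^{\gamma_0}}{\lambda}\|f\|_1\qquad(f\ge0,\ \lambda>0,\ N\ge1).
\end{align}
It holds trivially with $\gamma_0=1$. The next lemma reduces \thmref{mainthm}(ii) to improving this exponent. It sums weak type bounds in the manner of Stein and Weiss \cite{sw}.

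\begin{lem}\label{reduce}
Assume \eqref{gap} and \eqref{weak}, and let $\gamma>\gamma_0\ge 0$. Then $\beta_Xf\to\int f\,d\mu$ almost everywhere for all $f\in L(\log L)^\gamma$.
\end{lem}

\begin{proof}
Let $f\ge0$. For $j\ge1$ put $f_j=f\,\one_{e^{j-1}<f\le e^j}$ and
\[ P_j=\max_{t\le j/\theta}\alpha_tf_j,\qquad Q_j=\sup_{t>j/\theta}\Big|\alpha_t\Big(f_j-\int f_j\,d\mu\Big)\Big| . \]
Then $\sup_t\alpha_tf\le1+\|f\|_1+\sum_jP_j+\sum_jQ_j$. By \eqref{gap},
\[ \|Q_j\|_2^2\ll\sum_{t>j/\theta}e^{-2\theta t}e^j\|f_j\|_1\ll e^{-j}\|f\|_1, \]
so $\mu\{\sum Q_j>1\}\ll\|f\|_1$. Applying \eqref{weak} to dyadic values of $\lambda$ gives
\[ \mu\{P_j>1\}+\int P_j\,\one_{j^{-2}<P_j\le1}\,d\mu\ll j^{\gamma_0}\log(2j)\,\|f_j\|_1 . \]
As $\sum j^{-2}<2$, it follows that $\mu\{\sum P_j>3\}\ll_\gamma\sum j^\gamma\|f_j\|_1$. Therefore
\begin{align}\label{orlicz}
\mu\Big\{\sup_t\alpha_tf>6\Big\}\ll_\gamma\int f\log^\gamma(e+f)\,d\mu ,
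\end{align}
the case $\|f\|_1>1$ being trivial.

If $f$ is bounded, \eqref{gap} and \eqref{vol} show that $\|\beta_Xf-\int f\|_2$ decays like a power of $X$. So we have convergence almost everywhere along $X=(1+1/m)^n$ for each $m$. For $f\ge0$ the function $V(X)\beta_Xf$ increases with $X$, so \eqref{vol} gives convergence along all $X$. For general $f$, apply \eqref{orlicz} to $m|f|\one_{|f|>n}$, and let $n\to\infty$ and then $m\to\infty$.
\end{proof}

\begin{rmk}\label{llogl}
If we use the trivial estimate $\|P_j\|_1\ll j\|f_j\|_1$ in place of \eqref{weak}, the same proof gives convergence for $f\in L\log L$.
\end{rmk}

\section{Sets with a large maximal function}\label{lower}
In this section we construct the sets needed for \thmref{mainthm}(i). Put $u_i=\sqrt i$, and divide the large primes into the blocks
\[ \mc P_i=\{p\colon u_{i-1}<\log p\le u_i\}. \]
The prime number theorem with the classical error term gives $\sum_{p\in\mc P_i}1/p=(2i)^{-1}(1+O(1/i))$. Since $u_i-u_{i-1}\ll1/u_i$, we get
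\begin{align}\label{block}
|\mc P_i|=\frac{e^{u_i}}{2i}\big(1+O(1/u_i)\big).
\end{align}
Let $C_0$ be a large constant and put
\[ w_i=\frac1{2i}\Big(1-\frac{C_0}{u_i}\Big). \]
Fix $i_0\ge256$ so large that $0<bw_i\le1/4$ for $i\ge i_0$, and that these blocks lie beyond $S$.

An \emph{admissible system} consists of a finite set $I$ of integers $i\ge i_0$ and real numbers $\phi_{i,\tau}$, for $i\in I$ and $1\le\tau\le b$, such that
\begin{align}\label{adm}
\sqrt{u_i}\le ah_\tau u_i-\phi_{i,\tau}\le u_i-\sqrt{u_i}.
\end{align}
In particular $u_i\le\phi_{i,\tau}\ll u_i$. We put $\phi_{i,0}=0$. A \emph{pattern} is a vector $(\tau_i)\in\{0,1,\dots,b\}^I$. Its \emph{level} is $\sum_i\phi_{i,\tau_i}$, and its \emph{weight} is the product of the $w_i$ with $\tau_i\ne0$. Let $W(\ell)$ be the total weight of the patterns of level $\ell$.

\begin{lem}\label{sets}
Assume \eqref{free}. Take an admissible system and numbers $\ell,t\ge1$ with $W(\ell)>0$. Then there is a $K$-invariant set $F\subset\Omega$ with
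\[ \mu(F)\le\frac{3t\,e^{-\ell}}{W(\ell)}, \]
such that $\sup_X\beta_X\one_F\gg e^{-\ell}\ell^{1-b}$ outside a set of measure at most $6e^{-t}$.
\end{lem}

\begin{proof}
Put $m_{i,\tau}=\lceil\exp(ah_\tau u_i-\phi_{i,\tau})\rceil$. Let $\mc R_{i,0}$ be the set of elements of $\prod_{p\in\mc P_i}G_p/K_p$ which have exactly $m_{i,\tau}-1$ coordinates of type $\xi_\tau$ for each $1\le\tau\le b$, and whose other coordinates are trivial. For $\tau\ge1$ define $\mc R_{i,\tau}$ in the same way, but with one more coordinate of type $\xi_\tau$.

Starting from an element of $\mc R_{i,0}$, we obtain an element of $\mc R_{i,\tau}$ by changing one trivial coordinate. By \eqref{deg} there are at least $(|\mc P_i|-\sum_{\tau'}m_{i,\tau'})e^{\rho_\tau u_{i-1}}$ ways to do this, and each element of $\mc R_{i,\tau}$ arises $m_{i,\tau}$ times. By \eqref{block} and \eqref{adm}, we have $\sum_{\tau'}m_{i,\tau'}\ll|\mc P_i|/u_i$, and the rounding in $m_{i,\tau}$ costs a factor $1+O(1/u_i)$. Since $\rho_\tau+1=ah_\tau$, we obtain for large $C_0$ that $\mc R_{i,0}\ne\emptyset$ and
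\[ |\mc R_{i,\tau}|\ge w_i\,e^{\phi_{i,\tau}}\,|\mc R_{i,0}| . \]
Let $\mc R_0=\prod_{i\in I}\mc R_{i,0}$, and let $\mc R$ be the disjoint union of the sets $\prod_{i\in I}\mc R_{i,\tau_i}$ over the patterns of level $\ell$. These are finite subsets of $G/K$, invariant under $K$ on the left, and
\begin{align}\label{ratio}
|\mc R|\ge e^\ell\,W(\ell)\,|\mc R_0| .
\end{align}

Next we find a $K$-invariant set $E$ with
\begin{align}\label{E}
\mu(E)\le3t/|\mc R|,\qquad\mu\{\omega\colon\omega\mc R\cap E=\emptyset\}\le6e^{-t}.
\end{align}
If $t\ge|\mc R|$ we take $E=\Omega$. Otherwise, recall that the $K$-orbits are countably separated, as $K$ is compact. By \eqref{free} there is thus a finite partition of $\Omega$ into $K$-invariant cells such that, for $\omega$ outside a set of measure $e^{-t}$, the points $\omega g$ with $g\in\mc R$ lie in different cells. Put each cell into $E$ independently with probability $t/|\mc R|$. The two measures in \eqref{E} then have expectations at most $t/|\mc R|$ and $2e^{-t}$, so Markov's inequality provides a suitable $E$.

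Let $F=\{\omega\colon\omega\mc R_0\cap E\ne\emptyset\}$. Then $\mu(F)\le|\mc R_0|\mu(E)$, and the bound for $\mu(F)$ follows from \eqref{ratio}.

Now suppose that $\omega g\in E$ for some $g\in\mc R$, with pattern $(\tau_i)$. For each $i$ with $\tau_i\ne0$, choose one of the $m_{i,\tau_i}$ primes in $\mc P_i$ at which $g$ has type $\xi_{\tau_i}$. Let $g'$ be the part of $g$ at the chosen primes. Then $g=g'g''$ with $g''\in\mc R_0$, and so $\omega g'\in F$. Different choices give different cosets $g'K$, and all of them have height at most
\[ X=\exp\Big(\sum_{\tau_i\ne0}h_{\tau_i}u_i\Big). \]
As $\phi_{i,\tau}\ge u_i$, we have $\log X\ll\ell$. By \eqref{vol},
\[ \beta_X\one_F(\omega)\ge\frac1{V(X)}\prod_{\tau_i\ne0}m_{i,\tau_i}\ge\frac{X^ae^{-\ell}}{V(X)}\gg e^{-\ell}\ell^{1-b}. \qedhere \]
\end{proof}

A weak $(1,1)$ inequality would thus force $W(\ell)\ll\ell^{b-1}$. This is the size of $W(\ell)$ when the levels are spread evenly over the integers. We now choose the $\phi_{i,\tau}$ so that they are not. As in Erd\H os' work on Bernoulli convolutions \cite{er}, the unevenness is detected by Fourier coefficients which do not decay.

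\begin{lem}\label{resonance}
There is $c_0>0$ such that for every large $n$ there are an admissible system and a level $1\le\ell\ll2^n$ with
\[ W(\ell)\gg2^{(b-1+c_0)n}. \]
For $PGL_2$ with the height of section~\ref{examples} we can take $c_0=\frac15\log_2(1.29)>\frac1{14}$.
\end{lem}

\begin{proof}
Let $I=\{i\ge i_0\colon u_i<2^{n+2}\}$. If $2^{k+2}\le u_i<2^{k+3}$, choose
\[ \phi_{i,\tau}\in2^k\mf Z\quad\text{with}\quad u_i/4\le ah_\tau u_i-\phi_{i,\tau}\le u_i/2 . \]
This system is admissible, since $u_i\ge16$. The total weight of all patterns is
\[ \prod_{i\in I}(1+bw_i)\asymp2^{bn}. \]
Choose a pattern with probability proportional to its weight, so that the $\tau_i$ are independent. Its level $\Sigma$ is a non-negative integer, and $\EE\Sigma\ll\sum_{i\in I}w_iu_i\ll2^n$.

Write $e(x)=e^{2\pi\sqrt{-1}\,x}$ and let $1\le j\le n$. Then $\EE\,e(\Sigma/2^j)$ is a product over $i\in I$, in which the factors with $u_i\ge2^{j+2}$ equal $1$. There are fewer than $4^{j+2}$ other factors. Each has real part at least $1-\delta_i$, where
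\[ \delta_i=w_i\sum_{\tau=1}^b\big(1-\cos(2\pi\phi_{i,\tau}/2^j)\big). \]
We have $\delta_i\le1/2$ and $\delta_i\ll w_iu_i^2\,4^{-j}\le4^{-j}$. Hence $|\EE\,e(\Sigma/2^j)|\ge\eta$, with $\eta>0$ independent of $j$ and $n$. So there are $\zeta_j$ of modulus one such that the function
\[ \Psi(m)=\sum_{j=1}^n\mathrm{Re}\big(\zeta_j\,e(m/2^j)\big) \]
satisfies $\EE\Psi(\Sigma)\ge\eta n$. As $\Psi\le n$, the event $\Psi(\Sigma)\ge\eta n/2$ has probability at least $\eta/2$. For a suitable constant $C$, Markov's inequality then gives
\begin{align}\label{biased}
\PP\big(\Psi(\Sigma)\ge\eta n/2,\ \Sigma\le C2^n\big)\ge\eta/4 .
\end{align}

On the other hand, let $m$ be uniformly distributed modulo $2^n$. The $j$-th term of $\Psi(m)$ depends only on the lowest $j$ binary digits of $m$, and it changes sign with the $j$-th digit. The terms are therefore martingale differences bounded by $1$. By the Azuma--Hoeffding inequality, at most $2^ne^{-\eta^2n/8}$ residues satisfy $\Psi(m)\ge\eta n/2$. In view of \eqref{biased}, some $\ell\le C2^n$ has $\PP(\Sigma=\ell)\gg2^{-n}e^{\eta^2n/8}$. This proves the first assertion with $c_0=\eta^2/(8\log2)$. Note that $\ell\ne0$ for large $n$, since $W(0)=1$.

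For $PGL_2$, let $I_k$ be the set of $i$ with $2^{k-1}+\sqrt{u_i}/2\le u_i\le2^k-\sqrt{u_i}$. These sets are disjoint, and the choice $\phi_{i,1}=2^k$ for $i\in I_k$ satisfies \eqref{adm}. As $k\to\infty$, we have $\sum_{i\in I_k}w_i\to v:=\log2$ and $\max_{i\in I_k}w_i\to0$. Within $I_{k-4}\cup\dots\cup I_k$ we can reach the level $2^k$ by taking one index from $I_k$. For each $1\le j\le4$ we can also reach it by taking two indices from $I_{k-j}$ and one from each $I_r$ with $k-j<r<k$. The total weight of these choices tends to
\[ v+\tfrac12(v^2+v^3+v^4+v^5)=1.2953\ldots, \]
so it exceeds $1.29$ for $k\ge k_0$, say. We make such choices independently for all multiples $k$ of $5$ in $[k_0,n]$. This gives a level $\ell\le2^{n+1}$ with $W(\ell)\gg1.29^{n/5}$. Finally, $2^{5/14}<1.281$.
\end{proof}

\section{Estimation of the maximal function}\label{upper}
In this section we assume \eqref{gap} and prove \eqref{weak} with some $\gamma_0<1$. Fix $f\ge0$ with $\|f\|_1=1$. Let $M\ge2$ be a large constant, to be chosen in \lemref{anti}. Given a large $N$, define $J$ by $M^{J-1}<N\le M^J$.

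Let $G^{(0)}$ be the product of the $G_p$ with $\log p\le1$. For $1\le k\le J$, let $G^{(k)}$ be the product of those with $M^{k-1}<\log p\le M^k$. Normalize the Haar measures so that each $K_p$ has volume one, and let $Z_k$ be the total mass of $H(g)^{-a}dg$ on $G^{(k)}$. By \eqref{local} and Mertens' theorem,
\begin{align}\label{Z}
Z_k\le C_1M^b,\qquad Z:=Z_0Z_1\cdots Z_J\le C_1M^{bJ},
\end{align}
with $C_1\ge3$ independent of $M$. Let $x,g_0,\dots,g_J$ be independent, where $x\in\Omega$ has law $f\,d\mu$ and $g_k\in G^{(k)}$ has law $Z_k^{-1}H(g)^{-a}dg$. Put
\[ s_k=\lceil\log H(g_k)\rceil,\qquad\mf s=(s_0,\dots,s_J). \]

Given $\mf s$, let $\nu_k$ be the operator $\varphi\mapsto\EE[\varphi(\,\cdot\,g_k)\mid s_k]$. For $-1\le k\le J$ define
\[ y_k=x\,(g_{k+1}\cdots g_J)^{-1},\qquad\psi_k=\nu_{k+1}\cdots\nu_Jf,\qquad U_k=\psi_k(y_k). \]
Conditionally on $\mf s$, the point $y_k$ has density $\psi_k$. The variable $U_k$ depends only on $x,g_{k+1},\dots,g_J$. We write $\psi_{\mf s}$ for $\psi_{-1}$ and $U$ for $U_{-1}$.

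We have $\psi_{\mf s}=\nu_0\cdots\nu_k\psi_k$ and $y_{-1}g_0\cdots g_k=y_k$. In the average $\nu_0\cdots\nu_k$, the coset of $g_0\cdots g_k$ has mass at least $Z^{-1}H(g_0\cdots g_k)^{-a}$. Keeping only this term, we find
\begin{align}\label{back}
U_k\le Z\,e^{a(s_0+\dots+s_k)}\,U .
\end{align}

\begin{lem}\label{anti}
For a suitable $M$ there is $\delta>0$ such that, for all $\Lambda>0$,
\[ \PP\big(\Lambda\le U\le\Lambda e^{J^3}\big)\ll J\Lambda^{-1}+N^{-\delta}. \]
\end{lem}

\begin{proof}
Call this event $\mc E$. We may assume that $J$ is large in terms of $M$. For $J/2<k\le J$ put $\Lambda_k=\Lambda e^{\theta M^k/2}$, and consider the events
\[ \mc A_k=\{U_k\le\Lambda_k,\ s_k\ge M^k/2\},\qquad\mc B_k=\{U_k>\Lambda_k,\ s_k=0\}. \]
We show that many of these events occur with high probability, while on $\mc E$ very few of them do.

Put $\kappa=C_1^{-1}M^{-b}$. By \eqref{Z}, $\PP(s_k=0)=Z_k^{-1}\ge\kappa$. Also
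\[ \PP(s_k\ge M^k/2)\ge1-\prod_{M^k/2<\log p\le M^k}z_p^{-1}\ge\frac13\ge\kappa , \]
since the product tends to $2^{-b}$. So $\mc A_k\cup\mc B_k$ has probability at least $\kappa$, conditionally on $x,g_{k+1},\dots,g_J$. Let $n_1$ be the number of $k$ for which $\mc A_k$ occurs, and $n_2$ the number for which $\mc B_k$ occurs. Conditioning successively gives $\EE\,e^{-n_1-n_2}\le(1-\kappa/2)^{J/2}\le e^{-\kappa J/4}$, and so
\begin{align}\label{many}
\PP(n_1+n_2\le\kappa J/8)\le e^{-\kappa J/8}.
\end{align}

To treat $\mc A_k$, condition on a value of $\mf s$ with $s_k\ge M^k/2$. Let $\varphi=\psi_k\one_{\psi_k\le\Lambda_k}$ and $B=\{\psi_{\mf s}\ge\Lambda\}$. Then $\|\varphi\|_1\le1$, $\|\varphi\|_2^2\le\Lambda_k$ and $\mu(B)\le\Lambda^{-1}$. The operator $\nu_0\cdots\nu_k$ is an average of operators $T_g$ with $H(g)\ge e^{s_k-1}$. By \eqref{gap} and the Cauchy--Schwarz inequality,
\[ \PP(U\ge\Lambda,\ U_k\le\Lambda_k\mid\mf s)=\int_B\nu_0\cdots\nu_k\varphi\,d\mu\ll\Lambda^{-1}+e^{-\theta M^k/2}(\Lambda_k/\Lambda)^{1/2}. \]
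The last term equals $e^{-\theta M^k/4}$, and $M^k\ge\sqrt N$. Summing over $k$, we get
\begin{align}\label{noA}
\PP(\mc E,\ n_1>0)\ll J\Lambda^{-1}+Je^{-\theta\sqrt N/4}.
\end{align}

Now suppose that $\mc E$ and $\mc B_k$ both occur. From \eqref{back} and \eqref{Z} we get
\[ a(s_0+\dots+s_{k-1})\ge\theta M^k/2-J^3-\log Z\ge\theta M^k/4 . \]
Put $R_j=s_j/M^j$, and take $\sqrt M>16a/\theta$. Then $R_j\ge(k-j)\sqrt M$ for some $j<k$, since otherwise
\[ s_0+\dots+s_{k-1}\le M^{k+1/2}\sum_{r\ge1}rM^{-r}\le4M^{k-1/2}. \]
A given $j$ serves at most $R_j/\sqrt M$ values of $k$. Hence on $\mc E$ we have
\[ n_2\le\sum_{j<J}R_j',\qquad\text{where }R_j'=R_j\one_{R_j\ge\sqrt M}. \]
For $\log p\le M^j$, convexity gives $p^{\epsilon h(\xi)/M^j}-1\le M^{-j}(\log p)\,e^{\epsilon h(\xi)}$. So \eqref{local} yields
\[ \EE\,e^{\epsilon R_j}\le e^\epsilon\,\EE\,H(g_j)^{\epsilon/M^j}\le e^\epsilon\prod_{\log p\le M^j}\Big(1+O\Big(\frac{\log p}{pM^j}\Big)\Big)\le C_2, \]
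with $C_2$ independent of $j$ and $M$. It follows that $\EE\,e^{\epsilon R_j'/2}\le1+C_2e^{-\epsilon\sqrt M/2}$. We now fix $M$ so large that also $C_2e^{-\epsilon\sqrt M/2}\le\epsilon\kappa/32$. This is possible because $\kappa$ decays only like a power of $M$. Since the $R_j'$ are independent,
\begin{align}\label{fewB}
\PP(\mc E,\ n_2>\kappa J/8)\le e^{-\epsilon\kappa J/16}\,e^{\epsilon\kappa J/32}=e^{-\epsilon\kappa J/32}.
\end{align}
The lemma follows on adding \eqref{many}, \eqref{noA} and \eqref{fewB}, since $J\ge\log N/\log M$.
\end{proof}

\begin{lem}\label{saving}
The inequality \eqref{weak} holds with some $\gamma_0<1$.
\end{lem}

\begin{proof}
We may assume that $\delta\le1/3$ in \lemref{anti}. By homogeneity and a dyadic decomposition, it is enough to show for large $N$ that
\begin{align}\label{dyadic}
\lambda\,\mu\Big\{\max_{N/2<t\le N}\alpha_tf>\lambda\Big\}\ll N^{1-\delta}.
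\end{align}
This is trivial if $\lambda\le\sqrt N$, so let $\lambda>\sqrt N$.

Let $N/2<t\le N$. A coset with $t-1<\log H(g)\le t$ has a representative in $G^{(0)}\cdots G^{(J)}$, and its vector $\mf s$ satisfies $t\le|\mf s|\le t+J$, where $|\mf s|=\sum s_k$. By \eqref{vol} we have $V(e^t)^{-1}\le C_3N^{1-b}H(g)^{-a}$ for such $g$. Therefore
\[ \alpha_tf\le\sum_{t\le|\mf s|\le t+J}q_{\mf s}\psi_{\mf s},\qquad\text{where }q_{\mf s}=C_3N^{1-b}Z\,\PP(\mf s)\ll N\,\PP(\mf s). \]
Conversely, the cosets with $t\le|\mf s|\le t+J$ satisfy $|\log H(g)-t|\le J+1$. The sum of $H(g)^{-a}$ over them is $\ll JN^{b-1}$, again by \eqref{vol}. So the coefficients $q_{\mf s}$ in the last sum add up to at most $C_4J$.

Put $\Lambda=\lambda/(2C_4J)$. The terms with $\psi_{\mf s}(\omega)<\Lambda$ contribute at most $\lambda/2$ to $\alpha_tf(\omega)$. Hence, if $\omega$ lies in the set in \eqref{dyadic}, then either $\psi_{\mf s}(\omega)>\Lambda e^{J^3}$ for some $\mf s$ with $|\mf s|\le N+J$, or
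\[ \sum_{\mf s}q_{\mf s}\,\psi_{\mf s}(\omega)\,\one_{\Lambda\le\psi_{\mf s}(\omega)\le\Lambda e^{J^3}}>\lambda/2 . \]
There are $e^{O(J^2)}$ vectors with $|\mf s|\le N+J$, and $\|\psi_{\mf s}\|_1=1$. So the first alternative holds on a set of measure $\ll1/\lambda$. The integral of the sum in the second alternative is $\ll N\,\PP(\Lambda\le U\le\Lambda e^{J^3})$. By \lemref{anti} this is
\[ \ll N\big(J^2N^{-1/2}+N^{-\delta}\big)\ll N^{1-\delta}, \]
and \eqref{dyadic} follows from Markov's inequality.
\end{proof}

\section{Proof of Theorems~\ref{modthm} and~\ref{mainthm}}
We now put together the results of the last two sections.

\begin{proof}[Proof of \thmref{mainthm}]
Part (ii) follows from \lemref{reduce} and \lemref{saving}.

For part (i), let $c_0$ be as in \lemref{resonance} and let $0<c<c_0$. For each large $n$, take the system and the level $\ell_n\ll2^n$ given by that lemma. Let $F_n$ be the set given by \lemref{sets} with $t=n$, and put $\lambda_n=e^{-\ell_n}2^{(1-b)n}$. Then
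\[ \mu(F_n)\ll n\,\lambda_n2^{-c_0n},\qquad\log(e+n/\lambda_n)\ll2^n, \]
and $\sup_X\beta_X\one_{F_n}\gg\lambda_n$ outside a set of measure at most $6e^{-n}$. Define
\[ f=\sup_n\ n\lambda_n^{-1}\one_{F_n}. \]
This function lies in $L(\log L)^c$, because
\[ \int f\log^c(e+f)\,d\mu\ll\sum_nn\lambda_n^{-1}\,2^{cn}\mu(F_n)\ll\sum_nn^2\,2^{(c-c_0)n}<\infty . \]
By the Borel--Cantelli lemma, almost every $\omega$ satisfies $\sup_X\beta_Xf(\omega)\gg n$ for all large $n$. So this supremum is infinite almost everywhere. On a bounded range of $X$ there are only finitely many operators $\beta_X$, and each $\beta_Xf$ is integrable. Hence $\limsup_X\beta_Xf=\infty$ almost everywhere.
\end{proof}

\begin{proof}[Proof of \thmref{modthm}]
By section~\ref{examples}, both parts of \thmref{mainthm} apply to $Y$, and \lemref{resonance} allows $c=1/14$. By \eqref{AX} and \eqref{vol}, $A_X$ is a convex combination of the operators $\beta_{X/m^2}$, $m\le\sqrt X$, with coefficients $\asymp m^{-2}$. Thus $A_Xf\gg\beta_Xf$ for $f\ge0$, which gives (i). If the numbers $\beta_Xf(z)$ are finite and converge, then $A_Xf(z)$ has the same limit by dominated convergence. This gives (ii).
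\end{proof}

\begin{rmk}\label{group}
In the proof of \lemref{sets} we can also take $\Omega=G$ with Haar measure, and $E=K$. Then $F=\mc R_0^{-1}$, and the maximal function of $\one_F$ is $\gg\lambda_n$ on $\mc R^{-1}$. As $G$ is unimodular, \eqref{ratio} shows that the second set has measure $\gg2^{c_0n}\lambda_n^{-1}\mathrm{vol}(F)$. So the Hardy--Littlewood maximal operator of the height balls on $G/K$ is not of weak type $(1,1)$, even on indicator functions.
\end{rmk}

\begin{rmk}
Let $\gamma^*$ be the infimum of the exponents $\gamma$ for which \eqref{conv} holds almost everywhere for all $f\in L(\log L)^\gamma$. The proofs give $0.073<\gamma^*<1$. Using more partitions of $2^k$ in \lemref{resonance} improves the lower bound slightly. The saving in the upper bound is very small, and we do not know the value of $\gamma^*$.
\end{rmk}

\end{document}
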